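\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\x}{{\bf x}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\head}[1]{\smallskip\noindent{\bf\underline{#1:}}}
\newcommand{\piece}[1]{\smallskip\noindent\underline{\it #1:}}

\begin{document}

\title{SLIP: Signals of Linear sparsity Identified from their Power spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\x$ be a real or complex vector of length $n$ whose entries are non-zero
independently with probability $k/n$. We give a polynomial-time algorithm,
called SLIP, that recovers $\x$, up to the trivial ambiguities, from the
magnitudes of its $2n$-point Fourier transform. No masks or designed
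measurements are used. The best earlier guarantees need $k\le n^{1/2-\epsilon}$
for exact data and $k\le n^{1/4-\epsilon}$ for noisy data. We show that (a) with
exact data $k$ may be a small constant times $n$, and the failure probability
tends to zero with $k/n$, and (b) with Gaussian values and inverse-polynomial
adversarial noise, $k$ may be $n/\mathrm{polylog}(n)$.
\end{abstract}

\section{Introduction}

\head{Fourier Phase Retrieval}
A diffraction experiment records the Fourier magnitudes of an object and loses
the phases \cite{Mil}. In the discrete one-dimensional model the signal is
$\x=(x_0,\dots,x_{n-1})\in\F^n$, where $\F$ is $\mathbb R$ or $\mathbb C$. The
data are the $2n$ {\it intensities}
\[
I_j=\Big|\sum_{i=0}^{n-1}x_i e^{-\iota\pi ij/n}\Big|^2,\qquad 0\le j<2n,
\]
where $\iota^2=-1$. They do not change if $\x$ is shifted, multiplied by a
scalar of modulus one, or reversed and conjugated. We write $\x'\doteq\x$ if
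$\x'$ arises from $\x$ by these operations. A generic complex signal shares its
intensities with exponentially many inequivalent signals \cite{BP15}, so some
prior information is needed.

\head{Sparse Fourier Phase Retrieval}
Sparsity is such information. Jaganathan, Oymak and Hassibi \cite{JOH17} showed
that almost every sparse signal with aperiodic support is identified by its
intensities, even when the sparsity $k$ is linear in $n$. The guarantees for
efficient algorithms are much weaker. For a random support and continuously
distributed values, their algorithm TSPR succeeds when
$k={\cal O}(n^{1/2-\epsilon})$, and it is stable under noise when
$k={\cal O}(n^{1/4-\epsilon})$. The uniqueness results of \cite{RCLV} and the
Prony method of \cite{BP17} assume that the differences of support positions are
distinct, which on a grid forces $k={\cal O}(\sqrt n)$. The multidimensional
algorithm of \cite{NW} also stops below the square root of the grid size.
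Heuristics such as reweighted $\ell_1$-minimization \cite{JOH13}, which was
proposed to overcome this square-root bottleneck, and GESPAR \cite{SBE} come
without recovery guarantees. Integer-valued signals can be attacked by factoring
over $\mathbb Z$ \cite{RS,SSL}, but this does not apply to continuous values.

\head{Designed Measurements}
More is known when the measurements can be chosen. The SUPER algorithm of Cai,
Bakshi, Jaggi and Chen \cite{SUPER} needs ${\cal O}(k)$ designed intensities and
${\cal O}(k\log k)$ operations; see also \cite{PYLR,LN}. For arbitrary signals,
${\cal O}(\log n)$ randomly masked diffraction patterns suffice \cite{HL}. These
results do not cover the unmasked Fourier transform.

As far as we know, it has remained open whether any polynomial-time algorithm
recovers a random sparse signal from its Fourier intensities when $k\gg\sqrt n$.

\begin{table}[tbh]
\centering
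\begin{tabular}{c|l}
\hline
Notation & Definition\\
\hline\hline
$\x$ & Length-$n$ signal over $\F$ with independent entries.\\ \hline
$k$, $\rho$ & Expected sparsity, and density $\rho=k/n$. Each entry is zero with probability $1-\rho$.\\ \hline
$\nu$ & Law of a non-zero entry. It has a density on $\F$.\\ \hline
$I_j$ & The $j$-th Fourier intensity, $0\le j<2n$.\\ \hline
$f_t$, $f_{<t}$ & Coefficient of $z^t$ in a polynomial $f$, and $f \bmod z^t$.\\ \hline
$\|\cdot\|$ & Euclidean norm of a (coefficient) vector, or operator norm of a matrix.\\ \hline
\end{tabular}
\caption{Notation for the model}
\end{table}

\subsection{Our Contribution}

We answer this question by carrying the decoding schedule of SUPER over to
Fourier measurements. The signal model is that of \cite{JOH17}. The entries are
independent, and each is drawn from $\nu$ with probability $\rho=k/n$ and is zero
otherwise. The decoder knows $k$.

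\begin{thm}\label{thm:main}
(Main theorem) There are absolute constants $C,\rho_0>0$ and a deterministic
algorithm such that, for $C\ln n\le k\le\rho_0n$ and every $\nu$ with a density:
\begin{enumerate}
\item With probability $1-{\cal O}(\rho\ln^3(1/\rho))$ over $\x$, the algorithm
returns $\hat\x\doteq\x$ from the $2n$ intensities;
\item It uses ${\cal O}(n^2)+n\rho^{-{\cal O}(1)}$ arithmetic operations.
\end{enumerate}
\end{thm}

Thus the success probability tends to one for all $k=o(n)$ in this range. It
exceeds $0.99$ when $k$ is a small enough constant times $n$, and the running
time is then ${\cal O}(n^2)$. The operations are exact field operations,
conjugations, zero tests and square roots. Our second theorem shows that, at a
polylogarithmic cost in sparsity, ${\cal O}(\log n)$ bits of each intensity
suffice.

\begin{thm}\label{thm:noise}
(Noisy intensities) Let $\nu$ be the standard Gaussian law on $\F$, and let
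$\ln^9n\le k\le n/\ln^{25}n$. There are an absolute constant $C$ and an algorithm
for which the following holds with probability $1-o(1)$ over $\x$. Given any
$0<\eta\le n^{-2C}$, and the intensities with arbitrary errors of size at most
$\eta$:
\begin{enumerate}
\item The output $\hat\x$ has the same support as some $\x'\doteq\x$, and
$\|\hat\x-\x'\|\le n^C\eta$;
\item The running time is polynomial in $n$ and $\log(1/\eta)$.
\end{enumerate}
\end{thm}

The constants are not optimized, and the $\rho_0$ of our proof is very small.
Like \cite{JOH17}, both theorems use the oversampled transform. They say nothing
about the periodic problem of crystallography \cite{ELB}.

Section \ref{sec:over} explains the ideas. Sections \ref{sec:meas} and
\ref{sec:prop} describe the measurements and the properties of a random signal
that we need. Sections \ref{sec:alg} and \ref{sec:par} give the algorithm and its
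parameters. The two theorems are proved in Sections \ref{sec:perf} and
\ref{sec:noise}, and the lemmas in the Appendix.

\section{Overview/High-level Intuition}\label{sec:over}

SUPER first decodes a seed from very sparse measurements. It then moves through
denser and denser measurements, and keeps them usable by cancelling out the
components that are already resolved. In \cite{SUPER} this sequence of densities
is designed. Our starting point is that the autocorrelation of $\x$ already
contains such a sequence. The lag at distance $t$ from the largest non-zero lag
is a sum of about $\rho^2t$ products of non-zero entries, and all these entries
lie within distance $t$ of the two ends of the signal.

\subsection{Pieces of the puzzle}

\piece{Singletons and doubletons}
The outermost non-zero lags consist of one product each. If one factor is an
endpoint of the signal, we call the lag a singleton. It reveals the value of the
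other factor and its distance from an end, but not which end. Otherwise the lag
is a doubleton, and it shows that two entries lie at opposite ends.

\piece{Windows}
Suppose that $t$ positions are resolved at each end. After the products of
resolved entries are cancelled out, the next $w\le t$ lags are {\it linear} in
the next $w$ entries at each end. We call this system a window. It has $w$
equations and $2w$ unknowns, of which about $2\rho w$ are non-zero. This count
does not depend on how crowded the lags were before the cancellation, which is
why $\sqrt n$ plays no role.

\subsection{Putting the pieces together}

\piece{Seeding phase}
Singletons and doubletons resolve the first few non-zero entries at each end.

\piece{Growth phase}
We advance one position at a time, each time by a tree search in a window. The
number of branchings needed is at most the number of non-zero unknowns, and a
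rank test ensures that no wrong answer is accepted. The main step of the analysis
is a dimension count. It shows that two solutions of a window that differ at its
first position must differ in many places.

\piece{Cleaning-up phase}
The two ends are recovered with separate scale factors. Once they overlap in the
middle, a common non-zero entry fixes the ratio of these factors.

\piece{Noise}
Advancing one position at a time could amplify noise exponentially. For Theorem
\ref{thm:noise} we let the resolved length grow geometrically instead. Each stage
solves one convex program, which finds the new entries and also corrects the old
ones, so errors do not accumulate.

\subsection{Summary of the overview}

The three phases and the cancelling out come from \cite{SUPER}, which takes the
singleton terminology from \cite{PR}. Reading lags from the outside inwards is an
old idea. It appears in recursive phase retrieval from known boundary values
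\cite{HQ}, in backtracking for the turnpike problem \cite{SSL}, and in
\cite{JOH17}. Our tree search is a form of sequential decoding \cite{Fano}, and
the rank test is in the spirit of verification decoding \cite{LM}. The noisy
stages combine Newton iteration with the random-sign dual certificate of
compressive sensing \cite{CP}. What we add is a window decoder, and a proof that
the windows generated by the signal itself are solvable at constant density and
stably solvable at density $1/\mathrm{polylog}(n)$.

\section{Measurement Structure}\label{sec:meas}

Let ${\cal A}_m=\sum_ix_i\bar x_{i+m}$. Since
$I_j=\sum_{|m|<n}{\cal A}_me^{\iota\pi jm/n}$, an inverse Fourier transform
yields every ${\cal A}_m$. Let $p$ and $q$ be the first and last non-zero
positions of $\x$. Then $N=q-p$ is the largest $m$ with ${\cal A}_m\ne0$. If
$k\ge C\ln n$ with $C$ large, then $N\ge n/2$ with probability at least $1-1/n$.
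{\it From now on we condition on $p$ and $q$, with $N\ge n/2$.} The entries
remain independent. The two endpoints have law $\nu$, and the entries between
them keep their original law.

For $0\le t\le N$ put $a_t=x_{p+t}$ and $b_t=\bar a_{N-t}$. Define
\[
\alpha(z)=\sum_{t=0}^N\frac{a_t}{a_0}z^t,\qquad
\beta(z)=\sum_{t=0}^N\frac{b_t}{b_0}z^t,\qquad \gamma=\alpha\beta .
\]
Then $\alpha_0=\beta_0=1$ and $\gamma_t={\cal A}_{N-t}/{\cal A}_N$, so the
decoder knows $\gamma$. Exchanging $\alpha$ and $\beta$ amounts to reversing and
conjugating $\x$.

\begin{claim}\label{cl:cancel}
(Cancelling out) Let $w\le t$, $u=\sum_{j<w}\alpha_{t+j}z^j$ and
$v=\sum_{j<w}\beta_{t+j}z^j$. Then
$y=z^{-t}(\gamma-\alpha_{<t}\beta_{<t})\bmod z^w$ satisfies
\begin{equation}\label{eq:win}
y\equiv\beta_{<w}\,u+\alpha_{<w}\,v\pmod{z^w}.
\end{equation}
\end{claim}
\begin{IEEEproof}
Modulo $z^{t+w}$ we have $\gamma\equiv(\alpha_{<t}+z^tu)(\beta_{<t}+z^tv)$, and
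$z^{2t}uv\equiv0$.
\end{IEEEproof}

We call (\ref{eq:win}) the {\it window} $(t,w)$. We always require
$1\le w\le t/4$ and $t\le0.55N$. Equation $j$ of the window compares the
coefficients of $z^j$. Each {\it position} $j<w$ has two labelled {\it columns},
$z^j\beta$ and $z^j\alpha$ modulo $z^w$, which belong to the unknowns $u_j$ and
$v_j$. Both columns are $0$ in the equations before $j$ and $1$ in equation $j$.

A column is {\it active} if the true value of its unknown is non-zero, and $S$
denotes the set of active columns. For a set $S'$ of columns, $\cl(S')$ is the
set of all columns in its $\F$-span. A {\it null vector} is a solution of
(\ref{eq:win}) with $y$ replaced by $0$. It is {\it leading} if
$(u_0,v_0)\neq(0,0)$, in which case $u_0=-v_0\ne0$.

The columns are determined by the {\it taps} $a_i,b_i$ with $i<w$. Position $j$
involves the {\it window entries} $a_{t+j}$ and $a_{N-t-j}$. Since $w\le t$ and
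$t+2w\le N$, we have:
\begin{enumerate}
\item[(W1)] The $2w$ taps come from distinct entries of $\x$, and none of these
is a window entry.
\item[(W2)] Each window entry belongs to at most two columns. Two positions
involve equal or disjoint pairs of entries, and each pair occurs at most twice.
At most one position involves the same entry twice.
\end{enumerate}
The repetitions in (W2) occur only when the window covers the middle of the
signal.

\section{Signal Properties}\label{sec:prop}

\subsection{Seeding phase}

\begin{lem}\label{lem:sidon}
(No early collisions) Let $1/\rho\le T\le N/2$, and let $P$ be the set of
$0<i<T$ with $\alpha_i\neq0$ or $\beta_i\neq0$. With probability
$1-{\cal O}(\rho^4T^3)$, no $i\in P$ has $\alpha_i\beta_i\ne0$, and the sums
$i+j$ with $i\le j$ in $P\cup\{0\}$ are all distinct.
\end{lem}

\subsection{Growth phase}

\begin{lem}\label{lem:gen}
(No accidental cancellation) Almost surely, in every window:
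\begin{enumerate}
\item $u_j+v_j\ne0$ at each position $j$ that has an active column;
\item If $y$ lies in the span of a set $S'$ of columns, then $S\subseteq\cl(S')$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:dist}
(Distance) Almost surely, in every window in which at least $d$ of
$\beta_1,\dots,\beta_{w-1}$ are non-zero, every leading null vector has at least
$d$ non-zero entries.
\end{lem}

Let $w_d=\lceil2d/\rho\rceil$. Let ${\cal T}_d$ be the event that at least $d$ of
$\beta_1,\dots,\beta_{w_d-1}$ are non-zero. We call the window $(t,w_d)$
{\it good} if $|S|\le1000d$ and, for every column $\sigma$, no leading null vector
is supported on $S\cup\{\sigma\}$.

\begin{lem}\label{lem:good}
(Most windows are good) If $\rho_0$ is small enough, $\rho\le\rho_0$ and
$d\ge32$, then every window $(t,w_d)$ satisfies
\[
\Pr[\,{\cal T}_d\text{ holds and the window is not good}\,]\le2\cdot5^{-1000d}.
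\]
\end{lem}

\section{Reconstruction Algorithm}\label{sec:alg}

The algorithm has two parameters, $t_0$ and $d_0$, which are fixed in Section
\ref{sec:par}.

\subsection{Seeding phase}

\begin{enumerate}
\item For $t=1,\dots,t_0-1$, declare $t$ a singleton if $\gamma_t\ne0$ and $t$ is
not a sum of two earlier singletons.
\item If there are singletons, let $s$ be the smallest and set
$\alpha_s=\gamma_s$. For every other singleton $t$, set $\beta_t=\gamma_t$ if
$\gamma_{s+t}\ne0$, and set $\alpha_t=\gamma_t$ otherwise.
\item Set all other coefficients with $0<t<t_0$ to zero.
\end{enumerate}

\begin{claim}\label{cl:seed}
On the event of Lemma \ref{lem:sidon} with $T=2t_0$, this phase returns
$\alpha_{<t_0}$ and $\beta_{<t_0}$, possibly exchanged.
\end{claim}
\begin{IEEEproof}
For $0<t<T$, the sum $\gamma_t=\sum_{i+j=t}\alpha_i\beta_j$ has at most one
non-zero term. Indeed, two such terms would be $\alpha_i\beta_j$ and
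$\alpha_j\beta_i$, and then a positive index would be non-zero in both $\alpha$
and $\beta$.

If $t\in P$, then $\gamma_t$ equals the non-zero one of $\alpha_t,\beta_t$, and
$t=t+0$ is not a sum of two elements of $P$. If $t\notin P$ and $\gamma_t\ne0$,
then $t$ is such a sum. By induction, the singletons are the elements of $P$
below $t_0$. For distinct singletons $s$ and $t$, the only possible non-zero
terms of $\gamma_{s+t}$ are $\alpha_s\beta_t$ and $\alpha_t\beta_s$. So
$\gamma_{s+t}\ne0$ exactly when $s$ and $t$ belong to different polynomials.
\end{IEEEproof}

An exchange replaces $\x$ by an equivalent signal and only relabels the columns
of each window. We ignore it from now on.

\subsection{Growth phase}

For $t=t_0,\dots,\lfloor0.55N\rfloor$ we find $(\alpha_t,\beta_t)$ as follows. We
make attempts with $d=d_0,d_0+1,\dots,\lfloor\rho t/10\rfloor$ until one accepts,
and we declare failure if none does. Attempt $d$ works in the window $(t,w_d)$.

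\begin{enumerate}
\item {\it Cancelling out.} Compute $y$ as in Claim \ref{cl:cancel}.
\item {\it Search.} Start with $S'=\emptyset$ and go through $j=0,\dots,w_d-1$.
Let $V_j$ be the affine space of vectors supported on the current $S'$ that
satisfy equations $0,\dots,j-1$.
\begin{enumerate}
\item If every vector of $V_j$ satisfies equation $j$, leave $S'$ unchanged.
\item Otherwise branch in four ways, adding to $S'$ each subset of the two
columns at position $j$.
\end{enumerate}
Abandon a path if $V_{j+1}$ is empty or if it needs more than $1000d$ branchings.
The final sets $S'$ of the remaining paths are the {\it candidates}.
\item {\it Verification.} Accept a candidate $S'$ if no leading null vector is
supported on $\cl(S')$. In that case take any solution of (\ref{eq:win})
supported on $S'$, and return its entries $(u_0,v_0)$ as $(\alpha_t,\beta_t)$.
\end{enumerate}

All tests are done by Gaussian elimination. Given $y$, an attempt therefore costs
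$4^{1000d}w_d^{{\cal O}(1)}$ operations.

\begin{claim}\label{cl:grow}
Suppose that $\alpha_{<t}$ and $\beta_{<t}$ are correct and that the conclusions
of Lemma \ref{lem:gen} hold. Then an attempt that accepts returns the true
$(\alpha_t,\beta_t)$, and an attempt in a good window accepts.
\end{claim}
\begin{IEEEproof}
\underline{Accepted answers are correct:}
For a candidate $S'$, the vector $y$ lies in the span of $S'$, so
$S\subseteq\cl(S')$. The chosen solution and the true one thus differ by a null
vector supported on $\cl(S')$. If $S'$ is accepted, this null vector is not
leading.

\noindent\underline{The true support is a candidate:}
Follow the path that adds exactly the active columns. On this path $V_j$ contains
the true vector restricted to the positions before $j$. In case (a) this
restriction satisfies equation $j$, so $u_j+v_j=0$ and position $j$ has no active
column. Hence the search contains this path.

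At a position with two active columns, $\dim V_{j+1}=\dim V_j+1$. At a branching
with no active column, $\dim V_{j+1}=\dim V_j-1$. In all other cases the
dimension is unchanged, and $\dim V_0=0$. So the number of branchings is at most
the number of positions with an active column plus the number with two. This sum
is $|S|\le1000d$.

\noindent\underline{The true support is accepted:}
Each $\sigma\in\cl(S)\setminus S$ gives a null vector supported on
$S\cup\{\sigma\}$ with entry $1$ at $\sigma$. These vectors and the null vectors
supported on $S$ span all null vectors supported on $\cl(S)$. In a good window
none of them is leading, so no linear combination of them is leading.
\end{IEEEproof}

\subsection{Cleaning-up phase}

Let $\kappa=a_N/a_0$. The definitions give $\alpha_t=\kappa\bar\beta_{N-t}$ for
all $t$, and ${\cal A}_N=|a_0|^2\bar\kappa$. Pick $s\in[0.45N,0.55N]$ with
$\alpha_s\ne0$ and compute
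\begin{equation}\label{eq:clean}
\kappa=\alpha_s/\bar\beta_{N-s},\qquad
\alpha_t=\kappa\bar\beta_{N-t}\ \ (t>0.55N),\qquad
|a_0|=\sqrt{{\cal A}_N/\bar\kappa}.
\end{equation}
Output the coefficient vector of $|a_0|\alpha$. It is equivalent to $\x$.

\section{Parameters Design}\label{sec:par}

We take
\[
d_0=\lceil32\ln(1/\rho)\rceil,\qquad t_0=\lceil10d_0/\rho\rceil .
\]
Then $d_0\ge32$. If $k\ge C\ln n$ with $C$ large, then $2t_0\le n/4\le N/2$, so
Lemma \ref{lem:sidon} applies with $T=2t_0$. For $t\ge t_0$ we have
$\lfloor\rho t/10\rfloor\ge d_0$, and every attempt has $w_d\le t/5+1\le t/4$, as
required of a window.

\section{Performance of the Algorithm (Proof of the Main Theorem)}\label{sec:perf}

\head{Correctness}
By Claims \ref{cl:seed} and \ref{cl:grow}, the output is correct unless one of
the following events occurs.
\begin{enumerate}
\item $N<n/2$, or the cleaning-up phase finds no $s$. For large $C$ this has
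probability at most $1/n+(1-\rho)^{n/20-1}={\cal O}(\rho)$.
\item The event of Lemma \ref{lem:sidon} fails. This has probability
${\cal O}(\rho^4t_0^3)={\cal O}(\rho\ln^3(1/\rho))$.
\item ${\cal T}_d$ fails for some $d\ge d_0$ in the range of the algorithm. The
number of non-zero coefficients in question is binomial with mean at least
$1.9d$. By the Chernoff bound the total probability is at most
$\sum_{d\ge d_0}e^{-d/5}={\cal O}(\rho)$.
\item All these ${\cal T}_d$ hold, but for some $t$ the window with
$d=\lfloor\rho t/10\rfloor$ is not good. Each $d$ arises from at most $11/\rho$
values of $t$. By Lemma \ref{lem:good} the probability is at most
$(22/\rho)\sum_{d\ge d_0}5^{-1000d}={\cal O}(\rho)$.
\end{enumerate}

\head{Decoding complexity}
The inverse transform, the seeding phase and the cleaning-up phase take
${\cal O}(n^2)$ operations. We store $\gamma-\alpha_{<t}\beta_{<t}$ and update it
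in ${\cal O}(n)$ operations for each $t$, which is ${\cal O}(n^2)$ in total.

Let $X$ be the total cost of the attempts if none of events 1)--3) occurs, and
let $X=0$ otherwise. An attempt with $d>d_0$ is made only if the window
$(t,w_{d-1})$ is not good. By Lemma \ref{lem:good},
\[
\mathbf E[X]\le n\Big(4^{1000d_0}w_{d_0}^{{\cal O}(1)}
+\sum_{d>d_0}2\cdot5^{-1000(d-1)}\,4^{1000d}\,w_d^{{\cal O}(1)}\Big)
\le n\rho^{-C'}
\]
for an absolute constant $C'$. We stop the algorithm once the attempts have used
$n\rho^{-C'-1}$ operations. By Markov's inequality this adds at most $\rho$ to
the failure probability. Theorem \ref{thm:main} follows.

\section{Noisy Intensities (Proof of Theorem \ref{thm:noise})}\label{sec:noise}

Write $\ell=\ln n$. Let $K$ be a large constant, to be chosen at the end, and put
$\varepsilon=n^{-K}$. We assume that $\eta\le\varepsilon^2$ and that $n$ is large
in terms of $K$. The symbol $\poly$ denotes a factor $n^{{\cal O}(1)}$ whose
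exponent is absolute; in particular it does not depend on $K$. All probabilistic
events below concern $\x$ alone, so the noise may be chosen after $\x$.

With probability $1-o(1)$, every non-zero $|x_i|$ lies in $[n^{-2},n]$, the ratio
$|a_0/b_0|$ lies in $[\ell^{-1/4},\ell^{1/4}]$, and $\alpha_s\neq0$ for some
$s\in[0.45N,0.55N]$. On this event the non-zero coefficients of $\alpha$ and
$\beta$ have modulus in $[n^{-3},n^3]$. Each ${\cal A}_m$ is known to within
$\eta$ and $|{\cal A}_N|\ge n^{-4}$. So thresholding finds $N$, and we obtain
$\tilde\gamma$ with $\|\tilde\gamma-\gamma\|\le\poly\cdot\eta$.

\subsection{Seeding phase}

Run the seeding phase with $t_0$ replaced by $L_0=\lceil\ell^8/\rho\rceil$,
treating coefficients of $\tilde\gamma$ of modulus below $n^{-6}/2$ as zero.
Since $k\ge\ell^9$, Lemma \ref{lem:sidon} applies with $T=2L_0$. Its event fails
with probability ${\cal O}(\rho\ell^{24})=o(1)$. On that event each non-zero
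$\gamma_t$ with $t<2L_0$ is a single product, of modulus at least $n^{-6}$. Hence
all zero tests are correct. We obtain $\alpha_{<L_0}$ and $\beta_{<L_0}$ with
exact supports and with error at most $\poly\cdot\eta\le\varepsilon$.

\subsection{Properties of one scale}

Fix a scale $L$ with $L_0\le L\le N/3$, and define $r\in(0,1)$ by
$r^L=\varepsilon$. For a polynomial $f$ write $f^\flat(z)=f(rz)$. Put
\[
F=(\alpha_{<L})^\flat,\qquad G=(\beta_{<L})^\flat .
\]
In this section the columns are the polynomials $z^tG$ and $z^tF$ with
$0\le t<2L$, without truncation. The {\it value} of $z^tG$ is $\alpha_t$, and the
value of $z^tF$ is $\beta_t$. A column is active if its value is non-zero, and
$S$ is the set of active columns. A column is {\it old} if $t<L$ and {\it new}
otherwise.

For $S'\supseteq S$, let $\Phi_{S'}$ be the matrix of the columns in $S'$, each
scaled to norm one. In its domain consider the orthonormal vectors
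$\varphi=(F/\|F\|,0)$ and $\psi=(0,G/\|G\|)$, where the first component refers to
the columns $z^tG$. Both are supported on old columns, and
$\Phi_{S'}(\varphi-\psi)=0$.

\begin{lem}\label{lem:gram}
(Near-orthogonality) With probability $1-{\cal O}(n^{-2})$ we have
$\|F\|/\|G\|=\Theta(|b_0/a_0|)$, and for $S'=S$ and every $S'=S\cup\{\sigma\}$,
\[
\big\|\Phi_{S'}^*\Phi_{S'}-(\mathrm{Id}+\varphi\psi^*+\psi\varphi^*)\big\|\le1/\ell .
\]
\end{lem}

The lemma has two consequences.

\noindent\underline{Stability on the support:}
The matrix $\Gamma=\Phi_S^*\Phi_S$ vanishes on $\varphi-\psi$. On the orthogonal
complement $H$ of this vector, its eigenvalues are at least $1/2$. Let $(h,h')$
be supported on $S$ with $h_0=0$, and write
$(\|G\|h,\|F\|h')=\theta(\varphi-\psi)+\zeta$ with $\zeta\in H$. Then
$\|\zeta\|\le2\|Gh+Fh'\|$. Since $h_0=0$ and $F_0=1$, we also have
$|\theta|\le\|F\|\|\zeta\|$. As $1\le\|F\|,\|G\|\le\poly$, this gives
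\begin{equation}\label{eq:stab}
\|h\|+\|h'\|\le\poly\cdot\|Gh+Fh'\| .
\end{equation}

\noindent\underline{A dual certificate:}
Except with probability ${\cal O}(n^{-2})$, there is a vector $\lambda$ with
$\|\lambda\|\le\poly$ such that, for each unscaled column $\sigma$,
\begin{equation}\label{eq:cert}
\begin{aligned}
\sigma^*\lambda&=0&&\text{if $\sigma$ is old and active},\\
\sigma^*\lambda&=\sgn(\text{value of }\sigma)&&\text{if $\sigma$ is new and active},\\
|\sigma^*\lambda|&\le1/2&&\text{if $\sigma$ is new and inactive}.
\end{aligned}
\end{equation}
Here $\sgn(c)=c/|c|$. To construct $\lambda$, let $\chi$ have entry
$\sgn(\text{value of }\sigma)/\|\sigma\|$ at each new active $\sigma$, and $0$ at
each old active column. Then $\chi\in H$. Put $\lambda=\Phi_S\Gamma^+\chi$, where
$\Gamma^+$ is the pseudo-inverse. We get $\Phi_S^*\lambda=\chi$, which gives the
first two lines, and $\|\lambda\|\le2\|\chi\|\le\poly$.

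If $\sigma$ is new and inactive, Lemma \ref{lem:gram} gives
$\|\Phi_S^*\sigma\|\le\|\sigma\|/\ell$. The column norms differ by a factor
${\cal O}(\ell^{1/4})$. So $\sigma^*\lambda=(\Gamma^+\Phi_S^*\sigma)^*\chi$ is a
linear combination of the signs whose coefficient vector has norm
${\cal O}(\ell^{-3/4})$. Condition on the support of $\x$ and on $a_i,b_i$ for
$i<L$. This fixes the coefficients. Since $3L\le N$, the new columns involve
other entries of $\x$. The signs of these entries are independent and symmetric,
and each entry belongs to at most two columns. Grouping the terms by entry and
applying Hoeffding's inequality to the real and imaginary parts gives
$\Pr[|\sigma^*\lambda|>1/2]\le4\exp(-\Omega(\ell^{3/2}))$. A union bound over
$\sigma$ proves (\ref{eq:cert}).

\subsection{Growth phase}

We use the scales $L_{i+1}=\min(\lfloor1.8L_i\rfloor,\lfloor N/3\rfloor)$, and we
end with one stage at $L=\lfloor N/3\rfloor$. There are ${\cal O}(\ell)$ scales,
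so with probability $1-o(1)$ both (\ref{eq:stab}) and (\ref{eq:cert}) hold at all
of them. At the start of the stage with scale $L$ we maintain the following.

\smallskip\noindent{\it Invariant.} We have polynomials $\hat\alpha,\hat\beta$
with constant term $1$ and with the same supports as $\alpha_{<L},\beta_{<L}$.
For all $t<L$, both $r^t|\hat\alpha_t-\alpha_t|$ and $r^t|\hat\beta_t-\beta_t|$
are at most $\varepsilon$.

\smallskip\noindent\underline{Cancelling out:}
Put $\hat F=\hat\alpha^\flat$, $\hat G=\hat\beta^\flat$ and
$y=\tilde\gamma^\flat-\hat F\hat G$. The corrections we seek are
$u^\circ=(\alpha_{<2L})^\flat-\hat F$ and $v^\circ=(\beta_{<2L})^\flat-\hat G$.
They have norm at most $\poly\cdot\varepsilon$. The terms of $\alpha^\flat$ and
$\beta^\flat$ of degree at least $2L$ have norm at most
$\poly\cdot\varepsilon^2$. Expanding $\gamma^\flat=\alpha^\flat\beta^\flat$, we
see that $(u,v)=(u^\circ,v^\circ)$ satisfies
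\begin{equation}\label{eq:feas}
\|y-\hat Gu-\hat Fv\|\le n^{C_0}\varepsilon^2,\qquad
\|u\|,\|v\|\le n^{C_0}\varepsilon,\qquad u_0=v_0=0
\end{equation}
for an absolute constant $C_0$.

\noindent\underline{The convex program:}
The stage minimizes $\sum_{L\le t<2L}(|u_t|+|v_t|)$ subject to (\ref{eq:feas}),
over all $(u,v)$ supported on the old active columns and the new columns. An
additive error $\varepsilon^2$ in the objective and in the inequalities is
harmless below, so this takes polynomial time.

Let $(h,h')$ be the solution minus $(u^\circ,v^\circ)$. By (\ref{eq:feas}) and
the invariant, $\|Gh+Fh'\|\le\poly\cdot\varepsilon^2$. Let $E$ be the $\ell_1$
norm of $(h,h')$ on the inactive columns. On a new column the entry of
$(u^\circ,v^\circ)$ is a positive multiple of the value of that column. We use
$|c+c'|\ge|c|+\mathrm{Re}(\bar c'\,\sgn c)$ on the new active columns, and then
(\ref{eq:cert}). This shows that the objective of the solution exceeds that of
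$(u^\circ,v^\circ)$ by at least
\[
\mathrm{Re}\big((Gh+Fh')^*\lambda\big)+E/2 .
\]
The excess is at most $\varepsilon^2$, so $E\le\poly\cdot\varepsilon^2$. Applying
(\ref{eq:stab}) to the part of $(h,h')$ on $S$ now gives
$\|h\|+\|h'\|\le\poly\cdot\varepsilon^2$.

\noindent\underline{Restoring the invariant:}
For $t\le1.8L$, estimate $\alpha_t$ by $r^{-t}(\hat F_t+u_t)$ and $\beta_t$ by
$r^{-t}(\hat G_t+v_t)$. The error is at most
\[
\poly\cdot\varepsilon^{2-t/L}\le\poly\cdot\varepsilon^{1/5}.
\]
For large $K$, setting the estimates of modulus below $n^{-3}/2$ to zero gives
the exact supports. Let $L'\le1.8L$ be the next scale and $r'=\varepsilon^{1/L'}$.
For $t<L'$, the error times $(r')^t$ is at most
$\poly\cdot\varepsilon^{2-t/L+t/L'}\le\poly\cdot\varepsilon^{6/5}\le\varepsilon$.
So the invariant holds at $L'$.

\subsection{Cleaning-up phase}

The last stage covers all $t\le0.55N$. The first two formulas of (\ref{eq:clean})
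then give all of $\alpha$, with exact support and error
$\poly\cdot\varepsilon^{1/5}$. It remains to make the error proportional to
$\eta$.

Consider the polynomials with constant term $1$ and the support of $\alpha$. On
them define $\Psi(\alpha)=\alpha\beta$, where
$\beta_t=\bar\alpha_{N-t}/\bar\alpha_N$. We view $\Psi$ as a map between real
vector spaces. Within distance $n^{-4}$ of the true $\alpha$, its first two
derivatives are bounded by $\poly$.

\noindent\underline{The derivative is well conditioned:}
Let $\dot\alpha$ be a tangent direction at the true $\alpha$, and let $\dot\beta$
and $\dot\gamma=\beta\dot\alpha+\alpha\dot\beta$ be the induced derivatives. Then
$\|\dot\beta\|\le\poly\cdot\|\dot\alpha\|$. Apply Lemma \ref{lem:gram} once more,
at $L=\lfloor N/3\rfloor$ and with $\varepsilon$ replaced by
$\varepsilon_0=n^{-K_0}$ for a large absolute constant $K_0$. Put
$h=(\dot\alpha_{<2L})^\flat$, $h'=(\dot\beta_{<2L})^\flat$ and
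$m=\|h\|+\|h'\|$. Since $\alpha^\flat-F$ and $\beta^\flat-G$ have norm at most
$\poly\cdot\varepsilon_0$, inequality (\ref{eq:stab}) gives
\[
m\le\poly\cdot\big(\|\dot\gamma\|+\varepsilon_0m+\varepsilon_0^2\|\dot\alpha\|\big).
\]
Differentiating (\ref{eq:clean}) expresses $\dot\alpha$ through the coefficients
of $\dot\alpha$ and $\dot\beta$ with $t\le0.55N\le1.8L$. This gives
$\|\dot\alpha\|\le\poly\cdot\varepsilon_0^{-1.8}m$. For large $K_0$ the two
inequalities imply $\|\dot\alpha\|\le n^{C_1}\|\dot\gamma\|$, with $C_1$
absolute.

\noindent\underline{Refinement:}
We repeat the Gauss--Newton step
$\hat\alpha\leftarrow\hat\alpha+D\Psi(\hat\alpha)^+(\tilde\gamma-\Psi(\hat\alpha))$.
By the bounds above and Taylor's formula, there is an absolute constant $C_2$
such that an error $\delta\le n^{-C_2}/2$ becomes at most
\[
n^{C_2}(\delta^2+\eta)\le\delta/2+n^{C_2}\eta .
\]
Choose $K$ so large that the initial error $\poly\cdot\varepsilon^{1/5}$ is at
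most $n^{-C_2}/2$, and so that $\varepsilon^2\le n^{-2C_2}/4$. The error then
stays at most $n^{-C_2}/2$, and after ${\cal O}(\log(1/\eta))$ steps it is at
most $3n^{C_2}\eta$. Finally we multiply by the estimate of
$|a_0|=|{\cal A}_N/\alpha_N|^{1/2}$, which costs another factor $\poly$ in the
error. Theorem \ref{thm:noise} follows for a large enough $C\ge K$.

\section{Conclusion}

Random sparse signals can be recovered from their Fourier intensities in
polynomial time up to linear sparsity, and stably up to sparsity
$n/\mathrm{polylog}(n)$. We have not proved stability at linear sparsity. At a
fixed density, our failure bound is a small constant and does not tend to zero
with $n$. These two points and the periodic problem remain open.

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:sidon}}

The indices $0<i<T$ belong to $P$ independently, each with probability at most
$2\rho$. The expected number of them with $\alpha_i\beta_i\neq0$ is at most
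$\rho^2T$. A coincidence of sums has one of the forms $2i=j$, $i+j=l$, $i+j=2l$
or $i+j=l+m$, with distinct elements of $P$. The expected numbers of these are
${\cal O}(\rho^2T)$, ${\cal O}(\rho^3T^2)$, ${\cal O}(\rho^3T^2)$ and
${\cal O}(\rho^4T^3)$. Since $\rho T\ge1$, the last term dominates.
\hfill$\blacksquare$

\subsection{Proof of Lemma \ref{lem:gen}}

Fix a window and the support of $\x$. Let $\xi$ be the vector of non-zero window
entries. Dividing the taps by $a_0$ or $b_0$ is a smooth invertible change of
variables. So by (W1), the conditional law of $(a_0,b_0,\xi)$ given $\alpha_{<w}$
and $\beta_{<w}$ has a density. This conditioning fixes all columns.

Take a fixed non-zero linear form in the active unknowns. Its true value times
$a_0b_0$ is
\[
b_0\sum_ic_i\xi_i+a_0\sum_ic_i'\bar\xi_i ,
\]
where the $c_i$ and $c'_i$ are not all zero. This is a non-zero polynomial in the
real coordinates of $(a_0,b_0,\xi)$, so it is almost surely non-zero.

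Part 1) is the case of the form $u_j+v_j$. For part 2), suppose that some active
column lies outside the span of $S'$. Choose a functional that vanishes on this
span but not on that column. Its value at $y$ is a non-zero linear form in the
active unknowns, so almost surely $y$ is outside the span. There are only
finitely many windows, supports and sets $S'$. \hfill$\blacksquare$

\subsection{Proof of Lemma \ref{lem:dist}}

Condition on the support of $\x$, on $\alpha_{<w}$ and on $b_0$. By (W1), any $d$
of the non-zero coefficients among $\beta_1,\dots,\beta_{w-1}$ have a joint
density on $\F^d$. A leading null vector has $u_0\ne0$, so $u$ is invertible
modulo $z^w$ and
\[
\beta\equiv-\alpha v/u\pmod{z^w}.
\]
Fix a support of size $s<d$ for $(u,v)$. If there is a leading null vector with
this support, then the $d$ chosen coefficients lie in the image of a fixed smooth
map from an open subset of $\F^s$ to $\F^d$. This image has measure zero. There
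are finitely many supports and windows. \hfill$\blacksquare$

\subsection{Proof of Lemma \ref{lem:good}}

Write $w=w_d$, so that $\rho w\le3d$. Condition on taps for which ${\cal T}_d$
and the conclusion of Lemma \ref{lem:dist} hold. This fixes the columns. By (W1),
the window entries are still non-zero independently with probability $\rho$.

\noindent\underline{Size of $S$:}
Let $Y$ be the number of non-zero window entries. Then $|S|\le2Y$ and
$\mathbf E[64^Y]\le e^{63\rho\cdot2w}\le e^{378d}$. Hence
\[
\Pr[|S|>1000d]\le e^{378d}\,8^{-1000d}\le5^{-1000d}.
\]

\noindent\underline{Double positions:}
Suppose that more than $d/4-1$ positions have two active columns. By (W2), among
at most $w$ disjoint pairs of entries, at least $m=\lceil d/8-1\rceil$ pairs then
consist of two non-zero entries. The probability of this is at most
\begin{equation}\label{eq:doub}
(w\rho^2)^m/m!\le e^{\rho w}\rho^m\le e^{3d}\rho^{d/8-1}.
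\end{equation}

\noindent\underline{A null vector has a short witness:}
Now suppose that at most $d/4-1$ positions have two active columns, and that
$S\cup\{\sigma\}$ supports a leading null vector. Let $\Delta$ be the set of
positions with both columns in $S\cup\{\sigma\}$. Then $|\Delta|\le d/4$.

We build a set $W\subseteq S\cup\{\sigma\}$ by going through $j=0,\dots,w-1$,
starting from $W=\emptyset$. Let $Q_j$ be the space of vectors supported on the
current $W$ that satisfy the homogeneous equations $0,\dots,j-1$. Call a position
$j\notin\Delta$ {\it live} if some vector of $Q_j$ violates the homogeneous
equation $j$.
\begin{itemize}
\item If $j\in\Delta$, add both columns. Then $\dim Q_{j+1}=\dim Q_j+1$.
\item If $j$ is live and $S\cup\{\sigma\}$ has a column at $j$, add it and call
it a {\it hit}. The dimension is unchanged.
\item If $j$ is live and there is no such column, add nothing. The dimension
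drops by one.
\item Otherwise add nothing. The dimension is unchanged.
\end{itemize}
Since $\dim Q_0=0$, at most $|\Delta|$ live positions have no hit.

Every null vector supported on $S\cup\{\sigma\}$ is supported on $W$. Indeed, by
induction its restriction to the positions before $j$ lies in $Q_j$. A column of
$S\cup\{\sigma\}$ at $j$ is left out only in the fourth case, and then equation
$j$ forces its entry to be zero. Lemma \ref{lem:dist} now gives $|W|\ge d$. So
there are at least $h=\lceil d/2\rceil$ hits.

At each live position, up to the $h$-th hit, record whether the first column, the
second column or no column was added. This is a word over three letters of length
at most $h+|\Delta|\le d$, which we pad to length $d$. The set $\Delta$ and the
word determine the first $h$ hits, because the construction can be replayed from
them without knowing $S$.

\noindent\underline{Counting witnesses:}
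Fix $\sigma$, $\Delta$ and a word. They specify $2|\Delta|+h$ columns, all of
which except possibly $\sigma$ must be active. By (W2) this has probability at
most $\rho^{|\Delta|+(h-1)/2}$. Summing over all choices gives at most
\begin{equation}\label{eq:wit}
2w\cdot3^d(1+\rho)^w\rho^{d/4-1/2}\le6d\cdot3^de^{3d}\rho^{d/4-3/2}.
\end{equation}
For $d\ge32$, the sum of (\ref{eq:doub}) and (\ref{eq:wit}) is at most
$(C''\rho^{1/16})^d$ with $C''$ absolute. This is at most $5^{-1000d}$ when
$\rho_0$ is small enough. \hfill$\blacksquare$

\subsection{Proof of Lemma \ref{lem:gram}}

Let $f=a_0F$ and $g=b_0G$. Using $f,g$ in place of $F,G$ conjugates the matrices
in the lemma by a diagonal unitary matrix, so it suffices to treat $f$ and $g$.
Let $A$ and $B$ be their supports. Let $U\supseteq A$ and $V\supseteq B$ be the
sets of shifts of $g$ and of $f$, respectively, that occur in $S'$. Each estimate
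below fails with probability ${\cal O}(n^{-5})$, which allows a union bound over
$\sigma$.

\noindent\underline{Norms:}
Split $[0,L)$ into blocks of length $L_*=\lceil L/(K\ell)\rceil$. Then
$e^{-2}\le r^{L_*}\le e^{-1}$ and $\rho L_*\ge\ell^7/K$. By Bernstein's
inequality, $\sum|a_i|^2$ is at most $2\rho L_*$ on every block and at least
$\rho L_*/2$ on the first. The same holds for $b$. Hence
\begin{equation}\label{eq:norm}
\|f\|^2=\Theta(\rho L_*),\qquad\|g\|^2=\Theta(\rho L_*),
\end{equation}
which proves the first assertion.

\noindent\underline{Multiplicities:}
We have $|A|,|B|\le2\rho L$. Moreover, there is $\mu={\cal O}(\rho^2L+\ell)$ such
that each of the families
\[
(U+j)_{j\in B},\quad(U-j)_{j\in B},\quad(V+i)_{i\in A},\quad(V-i)_{i\in A},\quad
((U\setminus\{i\})-i)_{i\in A}
\]
covers every integer at most $\mu$ times. Indeed, the endpoints of $\x$ and the
column $\sigma$ contribute ${\cal O}(1)$ to each count. Since $3L\le N$, the rest
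of the count in the first four families is a sum of at most $L$ independent
indicators of mean $\rho^2$. In the last family the integer $0$ is not covered.
For any other integer, the pairs with that difference form two matchings, and
each matching gives such a sum. The Chernoff bound applies in all cases.

Condition on such a support. The non-zero coefficients of $f$ and $g$ are now
independent Gaussians of variance at most one. On $\ell^2(\mathbb Z)$ let $Z$ be
the shift, $\Pi_U$ the projection onto the coordinates in $U$, and ${\cal C}$ the
convolution with $g$. The operator ${\cal C}$ commutes with $Z$, and
$\|g\|\le\|{\cal C}\|=\max_{|z|=1}|g(z)|$. By Bernstein's inequality for
polynomials, this maximum is at most twice the maximum over $\lceil4\pi L\rceil$
equally spaced points. Gaussian tails therefore give
$\|{\cal C}\|={\cal O}(\sqrt{\rho L\ell})$. The same holds for $f$.

\noindent\underline{The off-diagonal block:}
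Before scaling, this block of the Gram matrix is
$\sum_{i\in A}f_i\Pi_U{\cal C}^*Z^i\Pi_V$. Row $i$ of the $i$-th term is
$f_ig^*$, and these rows together form $fg^*$. The remainder is
\[
\sum_{i\in A}f_iM_i,\qquad M_i=\Pi_{U\setminus\{i\}}{\cal C}^*Z^i\Pi_V .
\]
For a unit vector $h$,
\begin{align*}
\sum_i\|M_ih\|^2&=\sum_i\big\|\Pi_{(U\setminus\{i\})-i}\,{\cal C}^*\Pi_Vh\big\|^2
\le\mu\|{\cal C}\|^2,\\
\sum_i\|M_i^*h\|^2&\le2\sum_i\big\|\Pi_{V+i}\,{\cal C}\,\Pi_Uh\big\|^2
+2\sum_i|h_i|^2\|g\|^2\le4\mu\|{\cal C}\|^2 .
\end{align*}
Condition on $g$ and apply Theorem \ref{thm:tropp} to the real and imaginary
parts of the $f_i$. The remainder has norm
${\cal O}(\sqrt{\mu\ell}\,\|{\cal C}\|)={\cal O}(\ell\sqrt{\mu\rho L})$.

\noindent\underline{The diagonal blocks:}
The block for the shifts of $g$, minus $\|g\|^2\Pi_U$, equals
$\sum_{j\ne j'}\bar g_jg_{j'}\Pi_UZ^{j'-j}\Pi_U$. By Theorem \ref{thm:dec} it
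suffices to bound this sum with $g_{j'}$ replaced by $g'_{j'}$, where $g'$ is an
independent copy of $g$ with the same support. The new sum equals
\[
\sum_{j\in B}g'_j\,\Pi_U{\cal C}^*Z^j\Pi_U-(g^*g')\Pi_U .
\]
As above, the families $U+j$ and $U-j$ bound both variance parameters of the
first term by $\mu\|{\cal C}\|^2$. Also $|g^*g'|={\cal O}(\sqrt\ell\,\|g\|)$. So
the norm is again ${\cal O}(\ell\sqrt{\mu\rho L})$. The block for the shifts of
$f$ is handled in the same way.

\noindent\underline{Scaling:}
After the columns are scaled, $fg^*$ becomes the non-zero block of
$\varphi\psi^*$. By (\ref{eq:norm}), the total deviation is
\[
{\cal O}\Big(K\ell^2\sqrt{\frac{\mu}{\rho L}}\Big)
={\cal O}\Big(K\ell^2\sqrt{\rho+\frac{\ell}{\rho L}}\Big)
={\cal O}(K\ell^{-3/2})\le\frac1\ell ,
\]
because $\rho\le\ell^{-25}$ and $\rho L\ge\ell^8$. \hfill$\blacksquare$

\subsection{Matrix Gaussian Series and Decoupling}

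\begin{thm}\label{thm:tropp}
\cite{Tropp} Let $M_i$ be finitely many fixed complex $d_1\times d_2$ matrices,
and let $\xi_i$ be independent real standard Gaussians. Put
$s^2=\max\{\|\sum_iM_iM_i^*\|,\|\sum_iM_i^*M_i\|\}$. Then for all $\tau\ge0$,
\[
\Pr\Big[\Big\|\sum_i\xi_iM_i\Big\|\ge\tau\Big]\le(d_1+d_2)\,e^{-\tau^2/(2s^2)} .
\]
\end{thm}

\begin{thm}\label{thm:dec}
\cite{dlPMS} There is an absolute constant $C$ with the following property. Let
$(X_i)$ be a finite sequence of independent random variables, let $(X_i')$ be an
independent copy, and let $\phi_{ij}$ be measurable maps into a Banach space.
Then for all $\tau>0$,
\[
\Pr\Big[\Big\|\sum_{i\ne j}\phi_{ij}(X_i,X_j)\Big\|\ge\tau\Big]
\le C\,\Pr\Big[C\Big\|\sum_{i\ne j}\phi_{ij}(X_i,X'_j)\Big\|\ge\tau\Big].
\]
\end{thm}

\end{document}
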